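\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\TV}{{\rm TV}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Li}{{\rm Li}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}

\begin{document}

\title[Growth of quantum invariants and the unknot.]{Exponential growth of the quantum invariants of cusped hyperbolic three manifolds and detection of the unknot.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
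We prove that the Turaev-Viro invariants of every cusped hyperbolic three manifold grow exponentially along a sequence of roots of unity, with an explicit lower bound in terms of the hyperbolic volume. The bound follows from an exact linear relation, with exponentially small coefficients, between the invariants at different roots of unity. We deduce that the coloured Jones polynomials, and hence the finite type invariants, detect the unknot. We further show that every pseudo-Anosov mapping class of a surface with boundary has infinite order in the quantum representations, for a set of levels of positive lower density.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study how large the Witten-Reshetikhin-Turaev quantum invariants of a three manifold have to be. At the unitary roots of unity these invariants grow at most polynomially in the level. There they are the subject of the Asymptotic Expansion Conjecture, which Andersen formulated, and proved for finite order mapping tori, in \cite{A1}. For a finite order mapping class the growth is polynomial at all the other roots of unity as well. For hyperbolic manifolds one expects something entirely different.

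Let $X$ be a compact oriented three manifold bounded by tori, $r\geq 3$ an odd integer and $q$ a primitive $r$'th root of unity. We denote by $\TV_r(X,q)$ the $SO(3)$ Turaev-Viro invariant of $X$. It is the square norm of the vector which the Witten-Reshetikhin-Turaev TQFT assigns to $X$. The following is the version due to Chen and Yang \cite{CY} of the Volume Conjecture of Kashaev \cite{K} and Murakami and Murakami \cite{MM}.

\begin{conjecture}[Volume Conjecture]\label{VC}
If the interior of $X$ is hyperbolic, then
$$\lim_{r\to\infty}\frac{2\pi}{r}\log \TV_r(X,e^{2\pi i/r})=\Vol(X).$$
\end{conjecture}

Zagier's Modularity Conjecture \cite{Z} predicts similar growth as $q$ approaches any other fixed root of unity. The difficulty in proving lower bounds of this kind is that the invariants are oscillating sums, and one must exclude cancellation. The same difficulty has stood in the way of two further problems. The first asks whether the coloured Jones polynomials detect the unknot. The second is the following Conjecture of Andersen, Masbaum and Ueno \cite{AMU}.

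\begin{conjecture}[AMU Conjecture]\label{AMUC}
A pseudo-Anosov mapping class has infinite order in the quantum representations at all sufficiently large levels.
\end{conjecture}

To state our results, we index the roots of unity by rational numbers. If $\tau=r/N$ in lowest terms, with $r\geq3$ odd and $N$ even, then $e^{i\pi/\tau}$ is a primitive $r$'th root of unity, and we put
$$\TV(X;\tau)=\TV_r(X,e^{i\pi/\tau}).$$
The number $\tau+2j=(r+2jN)/N$ is again of this form. Our main Theorem applies to ideal triangulations with a semi-angle structure (see Section \ref{SS}). Every cusped hyperbolic three manifold has one, whose volume is the hyperbolic volume.

\begin{theorem}\label{main}
Suppose that $X$ has an ideal triangulation with a semi-angle structure of volume $V$. Then there are constants $d$, $C$, $\tau_*>0$ and functions $c_1,\ldots,c_d$ on $(0,\tau_*)$ with
$$|c_j(\tau)|\leq \tau^{-C}\exp\Big(-\frac{V}{\pi\tau}\Big),$$
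such that for all $\tau=r/N<\tau_*$ as above
\begin{equation}\label{rel}
\TV(X;\tau)=\sum_{j=1}^d c_j(\tau)\,\TV(X;\tau+2j).
\end{equation}
In particular, for all large even $N$ prime to $3$,
\begin{equation}\label{growth}
\max_{1\leq j\leq d}\ \TV_{2jN+3}\big(X,e^{i\pi N/(2jN+3)}\big)\ \geq\ N^{-C}\exp\Big(\frac{NV}{3\pi}\Big).
\end{equation}
For every cusped hyperbolic three manifold this holds with $V=\Vol(X)$.
\end{theorem}

By combining this with Lackenby's taut ideal triangulations, we settle the first of the two problems.

\begin{theorem}\label{unknot}
A knot in $S^3$ which has the same coloured Jones polynomials as the unknot is the unknot. Consequently every non-trivial knot is distinguished from the unknot by a rational valued finite type invariant.
\end{theorem}

Concerning the second problem we get the following, in every genus.

\begin{theorem}\label{AMUT}
Let $f$ be a pseudo-Anosov mapping class of a compact oriented surface with non-empty boundary. The odd levels $r$, for which $f$ has infinite order in the $SO(3)$ quantum representation for some colouring of the boundary, form a set of positive lower density.
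\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{VC} or Conjecture \ref{AMUC}. We have no control over which $j$ realizes the maximum in \eqref{growth}, we prove no upper bound, and closed surfaces are not covered. We do expect the exponent to be optimal. Indeed, for $\tau=2/N$ we have $e^{i\pi/(\tau+1)}=-e^{-2\pi i/(N+2)}$, and $e^{V/\pi\tau}=e^{NV/2\pi}$ is the growth predicted by Conjecture \ref{VC}.
\end{remark}

Let us outline the proof of Theorem \ref{main}. From the summand of the state sum we build a sequence of contour integrals $Z_k(\tau)$, which are meromorphic in $\tau>0$ and have three properties. For fixed $k$ they are exponentially small as $\tau\to0$. They satisfy a linear recurrence in $k$, whose coefficients are $2$-periodic in $\tau$. Finally $Z_N$ has a pole at $\tau=r/N$, from which one can read off $\TV(X;\tau)$. Now a meromorphic function of $\tau>0$ with values in a finite dimensional space is always a linear combination of its own translates by $2,4,\ldots,2d$. We apply this to the initial values of the recurrence. The coefficients are exponentially small by the first property, the relation propagates to all $k$ by the second, and it turns into \eqref{rel} by the third. The oscillating sum itself is never estimated.

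Let us comment on the works which are closest to ours. Exponential growth has been established for a number of families of manifolds, among them the fundamental shadow link complements \cite{BDKY} and, recently, classes of their Dehn fillings \cite{Sh}, \cite{MWYY}. Detcherry and Kalfagianni \cite{DK} showed that exponential growth implies Conjecture \ref{AMUC} and obtained many examples this way. Our deduction of Theorem \ref{AMUT} from Theorem \ref{main} is their argument. For other cases of Conjecture \ref{AMUC} see \cite{AMU}, \cite{MS}, \cite{D} and the references in the latter.

Knots with non-trivial Alexander polynomial are detected by the coloured Jones polynomials \cite{BG}, and Khovanov homology detects the unknot \cite{KM}. The statement of Theorem \ref{unknot} was announced by Andersen in the preprint \cite{A2}, by way of asymptotics at the unitary roots of unity. As far as we know that argument has not been published, and the statement has continued to be regarded as open. Our proof is independent of it.

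The idea that the invariants at $e^{2\pi i\tau}$ and $e^{-2\pi i/\tau}$ are linked by state integrals, which are analytic in $\tau$, is due to Garoufalidis and Zagier \cite{GZ}; see also \cite{GK}. That angle structures govern the decay of state integrals goes back to Andersen and Kashaev \cite{AK}, and the use of concavity along the contour to \cite{BGP}. Apart from a kernel, our integrand is built from the $6j$-symbol of the modular double \cite{TeV}. Liu, Ming, Sun, Wu and Yang \cite{LMSWY} have shown that Turaev-Viro type integrals of such symbols decay with the hyperbolic volume. Our recurrence is obtained by the counting argument of Wilf and Zeilberger \cite{WZ}, and the construction in Section \ref{SC} is a variant of the inflations of Jaco and Rubinstein \cite{JR}.

\section{The Turaev-Viro state sum and semi-angle structures.}\label{SS}

Let $X$ be a compact connected oriented three manifold with an ideal triangulation. Put $[n]=(q^n-q^{-n})/(q-q^{-1})$ and $[n]!=[1]\cdots[n]$. A colouring assigns an integer $x_e\geq0$ to each edge. For a face $f$ we let $T_f$ be the sum of its three colours, and we call the three numbers $T_f-2x_e$, $e\subset f$, its corner numbers. The colouring is admissible if all corner numbers are non-negative and all $T_f\leq r-2$.

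For a tetrahedron $\Delta$ let $T_1,\ldots,T_4$ be the sums belonging to its faces. Let $Q_1,Q_2,Q_3$ be the sums of the four colours which remain when a pair of opposite edges is omitted. The twelve differences $Q_m-T_i$ are the corner numbers of the faces of $\Delta$, and $\sum Q_m=\sum T_i$. The invariant is the following sum over admissible colourings (see \cite{TV}, \cite{DKY}):
\begin{multline}\label{TVsum}
\TV_r(X,q)=\sum_x\ \prod_e[2x_e+1]\ \prod_f(-1)^{T_f}\frac{\prod_{e\subset f}[T_f-2x_e]!}{[T_f+1]!}\\
\times\prod_\Delta\ \sum_y\frac{(-1)^y\,[y+1]!}{\prod_{i}[y-T_i]!\ \prod_{m}[Q_m-y]!}.
\end{multline}
Here $y$ runs over the integers with $\max T_i\leq y\leq\min Q_m$ and $y\leq r-2$. For $r=3$ only the zero colouring is admissible, so
\begin{equation}\label{TV3}
\TV_3(X,q)=1.
\end{equation}

Let $Z_r$ be the $SO(3)$ TQFT of \cite{BHMV}, at the primitive $2r$'th root of unity whose square is $q$. The solid tori with coloured cores form an orthonormal basis of the space of a torus.

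\begin{theorem}[Roberts; Benedetti \& Petronio; Detcherry, Kalfagianni \& Yang]\label{TQFT}
If $\partial X$ is a union of tori, then $\TV_r(X,q)=\|Z_r(X)\|^2$.
\end{theorem}

See \cite{Ro}, \cite{BP} and, for the $SO(3)$ theory, Section 3 of \cite{DKY}. In particular the invariant of a solid torus is $1$.

Let $\Lambda(\alpha)=-\int_0^\alpha\log|2\sin t|\,dt$, and write $\vol(\alpha_1,\alpha_2,\alpha_3)=\sum\Lambda(\alpha_m)$. If the $\alpha_m$ are non-negative with sum $\pi$, this is the volume of the ideal tetrahedron with these angles. It vanishes when one of the angles is zero.

\begin{definition}
A semi-angle structure assigns to the three pairs of opposite edges of each tetrahedron angles $\alpha_1,\alpha_2,\alpha_3\geq0$ with sum $\pi$, such that the angles around each edge add up to $2\pi$. Its volume is the sum of $\vol(\alpha_1,\alpha_2,\alpha_3)$ over all tetrahedra.
\end{definition}

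Adding up the angles, we see that there are then as many edges as tetrahedra, and that $\partial X$ consists of tori. By subdividing the decomposition of Epstein and Penner \cite{EP} and inserting flat tetrahedra, one obtains on any cusped hyperbolic three manifold an ideal triangulation by positively oriented and flat ideal tetrahedra \cite{PP}. Its dihedral angles form a semi-angle structure of volume $\Vol(X)$.

\section{The double sine function.}\label{DS}

Let $s=s_\tau$ be the double sine function with periods $1$ and $\tau$. In the notation of \cite{TeV} it is $s(z)=S_b(z/b)$, $b=\sqrt\tau$. For $\tau>0$ and $0<\re z<1+\tau$,
\begin{equation}\label{int}
\log s(z)=\int_0^\infty\left(\frac{\sinh\big((\frac{1+\tau}2-z)x\big)}{2\sinh(x/2)\sinh(\tau x/2)}-\frac{1+\tau-2z}{\tau x}\right)\frac{dx}x .
\end{equation}
We recall its standard properties (see also \cite{Ru}). It is meromorphic in $z\in\C$ and $\tau\in\C\setminus(-\infty,0]$. Its poles are $-a-a'\tau$ and its zeros are $1+\tau+a+a'\tau$, for integers $a,a'\geq0$, counted with multiplicity. Near $z=0$ we have $s(z)\sim\sqrt\tau/2\pi z$, and
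\begin{equation}\label{FE}
\frac{s(z+\tau)}{s(z)}=2\sin\pi z,\qquad \frac{s(z+1)}{s(z)}=2\sin\frac{\pi z}\tau,\qquad s(z)s(1+\tau-z)=1.
\end{equation}
As $\im(z/\sqrt\tau)\to\pm\infty$ with $\re(z/\sqrt\tau)$ bounded we have, locally uniformly in $\tau$,
\begin{equation}\label{asy}
s(z)=\exp\Big(\mp\frac{i\pi}{2\tau}\Big(z-\frac{1+\tau}2\Big)^2+O(1)\Big).
\end{equation}
For real $\tau$ this gives $\log|s(z)|=\frac\pi\tau(\re z-\frac{1+\tau}2)|\im z|+O(1)$.

Put $(m)!=\prod_{a=1}^m2\sin(\pi a/\tau)$. By \eqref{FE}, the value at $m+1$ and the residue $\rho_m$ at $-m$ are
\begin{equation}\label{val}
s(m+1)=\frac{(m)!}{\sqrt\tau},\qquad \rho_m=\frac{(-1)^m\sqrt\tau}{2\pi\,(m)!}.
\end{equation}

For $0\leq\re z\leq1$ we define
$$\psi(z)=\int_{1/2}^z\log(2\sin\pi w)\,dw,\qquad \Psi=\re\psi .$$
Then $\Psi(\bar z)=\Psi(z)$ and $\Psi(1-z)=-\Psi(z)$, so $\Psi$ vanishes on the line $\re z=\frac12$. Integrating $\log(2\sin\pi w)=\log(1-e^{2\pi iw})-i\pi(w-\frac12)$ we get
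\begin{equation}\label{Li}
\Psi(\theta+iv)=\pi(\theta-\tfrac12)v-\frac1{2\pi}\im\Li_2(e^{2\pi i(\theta+iv)})
\end{equation}
for $v\geq0$, and for all $v$ if $0<\theta<1$. In particular $\Psi(\theta+iv)=\pi(\theta-\frac12)|v|+O(1)$.

\begin{lemma}\label{est}
For each $R$ there is a constant $C_R$ with the following property. Suppose $0<\tau\leq\frac12$, $\theta\in[0,1]$, $v\in\R$, $|\xi|\leq R$, and that $z=\theta+iv+\xi\tau$ has $\re z\geq\tau/2$. Then
$$\log|s(z)|\leq\frac1\tau\Psi(\theta+iv)+\pi(\re\xi-\tfrac12)|v|+C_R\log\frac1\tau .$$
\end{lemma}

\begin{proof}
Integrate the identity
$$\log(2\sin\pi w)=\int_0^\infty\Big(\frac2x-\frac{\cosh((\frac12-w)x)}{\sinh(x/2)}\Big)\frac{dx}x$$
in $w$ and compare with \eqref{int}. For $0\leq\re w\leq1$ this gives
$$\log s(w+\tfrac\tau2)-\frac{\psi(w)}\tau=\int_0^\infty\frac{\sinh((\frac12-w)x)}{\sinh(x/2)}\Big(\frac1{2\sinh(\tau x/2)}-\frac1{\tau x}\Big)\frac{dx}x .$$
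The real part of the first factor lies in $[-1,1]$. Substituting $x\mapsto x/\tau$, we see that $\log|s(w+\frac\tau2)|-\Psi(w)/\tau$ is bounded by an absolute constant.

Now write $z=w+\frac\tau2+a\tau$, where $a\geq0$ is the least integer for which $\re w\leq1$. Then $\re w\geq0$ and $a\leq R+1$. By \eqref{FE},
$$\log|s(z)|\leq\log|s(w+\tfrac\tau2)|+a\pi|v|+O(1).$$
The dilogarithm has modulus of continuity $O(\delta\log\frac1\delta)$ on the closed unit disc. Hence \eqref{Li} gives
$$\Psi(w)=\Psi(\theta+iv)+\pi\tau(\re\xi-\tfrac12-a)|v|+O(\tau\log\tfrac1\tau),$$
and the Lemma follows.
\end{proof}

For $\omega\in[0,\pi]$ and $|g|\leq(\pi-\omega)/2$ we put
$$D(\omega,g)=\vol\Big(\omega,\frac{\pi-\omega}2+g,\frac{\pi-\omega}2-g\Big).$$
This is even in $g$, and it vanishes when $|g|=(\pi-\omega)/2$.

\begin{lemma}\label{tangent}
For all $v\in\R$ we have $\Psi(\frac\omega{2\pi}+iv)\leq-gv-\frac1{2\pi}D(\omega,g)$.
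\end{lemma}

\begin{proof}
By continuity we may assume that $0<\omega<\pi$ and $|g|<(\pi-\omega)/2$. The triangle with vertices $0$, $1$ and $Y=e^{i\omega-2\pi v}$ has angle $\omega$ at $0$. Let $\gamma$ be its angle at $1$ and $\beta$ its angle at $Y$. We have
$$\vol(\omega,\beta,\gamma)=\im\Li_2(Y)+\arg(1-Y)\log|Y|=\im\Li_2(Y)+2\pi\gamma v,$$
so \eqref{Li} gives
$$\Psi=-\frac{\beta-\gamma}2v-\frac{\vol(\omega,\beta,\gamma)}{2\pi},\qquad \frac{\partial\Psi}{\partial v}=-\im\log(2\sin\pi z)=-\frac{\beta-\gamma}2 .$$
As $v$ runs through $\R$, $(\beta-\gamma)/2$ increases from $-(\pi-\omega)/2$ to $(\pi-\omega)/2$. Hence $\Psi$ is concave in $v$, and the right hand side in the Lemma is its tangent line of slope $-g$.
\end{proof}

\section{A linear relation between state sums.}\label{LR}

In this Section we prove a general Theorem about finite sums of products of quantum factorials. Let $\cN$ and $\cD$ be finite lists of affine functions on $\C^n$ with integer coefficients. Let $\mu\in\Z^n$, and let $\nu_\lambda\in\Z^n$, $a_\lambda\in\Z$ and $C_\lambda\in\C$, where $\lambda$ runs through a finite set. We consider
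\begin{equation}\label{term}
F_\tau(z)=e^{i\pi\mu\cdot z}\Big(\sum_\lambda C_\lambda e^{i\pi(2\nu_\lambda\cdot z+a_\lambda)/\tau}\Big)\prod_{L\in\cN}s(L(z))\prod_{L\in\cD}s(L(z))^{-1}.
\end{equation}
For $r\geq1$ let
$$\Omega_r=\{m\in\{0,\ldots,r-1\}^n\mid L(m)\geq1\text{ for all }L\in\cD\}.$$

\begin{definition}
We say that $F$ has natural boundaries if $1\leq L(m)\leq r$ for all $r$, all $m\in\Omega_r$ and all $L$ in $\cN$ and in $\cD$. For $\tau=r/N$ in lowest terms we then put
$$J(\tau)=\sum_{m\in\Omega_r}F_\tau(m).$$
\end{definition}

By \eqref{val}, all the double sines in this sum are finite and non-zero.

\begin{definition}
We say that $F$ has height at least $h$, if for each $\lambda$ there is a point $c=c^\lambda\in[-1,0)^n$ such that $0\leq L(c)\leq1$ for all $L$ in $\cN$ and in $\cD$, and such that for all $v\in\R^n$
\begin{equation}\label{height}
\sum_{L\in\cN}\Psi(L(c+iv))-\sum_{L\in\cD}\Psi(L(c+iv))-2\pi\nu_\lambda\cdot v\ \leq\ -h .
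\end{equation}
\end{definition}

\begin{theorem}\label{gen}
Suppose $F$ has natural boundaries and height at least $h$. Then there are $d$, $C$, $\tau_*>0$ and functions $c_j$ on $(0,\tau_*)$ with $|c_j(\tau)|\leq\tau^{-C}e^{-h/\tau}$, such that
$$J(\tau)=\sum_{j=1}^dc_j(\tau)J(\tau+2j)$$
for all rational $\tau\in(0,\tau_*)$.
\end{theorem}

We first construct the integrals. They depend on an integer $k\geq2$ and on auxiliary parameters $\zeta=(u,\sigma,\eta)\in\C^n\times\C\times\C$, all of whose coordinates have modulus at most $\tau/10$. Fix an even integer $B$, which for each $L$ exceeds twice the sum of the absolute values of the coefficients of its linear part. We put
$$F_k^\lambda(z)=C_\lambda e^{i\pi\mu\cdot z+i\pi(2(\nu_\lambda+u)\cdot z+a_\lambda)/\tau}\prod_{L\in\cN}s(L(z)+\eta+Bk\tau)\prod_{L\in\cD}s(L(z)-Bk\tau)^{-1}.$$
By \eqref{FE} the factors of the last product equal $s(1+\tau-L(z)+Bk\tau)$. Consider the tube
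$$|\re z_i-c_i|\leq2k\tau,\qquad i=1,\ldots,n,$$
where $c=c^\lambda$. On it, by the choice of $B$, every factor is $s$ evaluated at a point with real part at least $\tau/2$. Hence $F_k^\lambda$ is holomorphic on the tube.

Write $v=\im z$ and $|v|=\sum|v_i|$. The argument of each factor has the form $L(c+iv)+\xi\tau$ or $1-L(c+iv)+\xi\tau$, with $|\xi|\leq{\rm const}\cdot k$. Hence there is a constant $C_1$, depending only on $F$ and $B$, such that on the tube
\begin{equation}\label{Fbound}
\log|F_k^\lambda(z)|\leq-\frac h\tau+C_1k|v|+\text{error}.
\end{equation}
By \eqref{asy} and \eqref{height} this holds for each fixed $\tau>0$ and $k$ with a bounded error. By Lemma \ref{est} it holds for fixed $k$ and $\tau\to0$ with error $O(\log\frac1\tau)$.

Fix an even integer $A$ with $\pi A\geq C_1+1$. We introduce the following function of one variable:
$$\kappa_k(z)=\big(s(-z)\,s(z+1+\sigma-k\tau)\big)^A .$$
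By \eqref{asy}, $\log|\kappa_k(z)|\leq-\pi Ak|\im z|+O(1)$ at infinity in vertical strips. It has \emph{right poles} at $a+a'\tau$ and \emph{left poles} at $k\tau-1-\sigma-a-a'\tau$, for $a,a'\geq0$. The right poles lie to the right of the line $\re z=c_i$. The left poles lie to the left of the line $\re z=c_i+(k+1)\tau$.

Suppose that no left pole coincides with a right pole. We can then choose an upward contour $\Gamma_i$ in the strip $|\re z-c_i|<2k\tau$, vertical outside a compact set, with the left poles on its left and the right poles on its right. We define
$$Z_k(\tau,\zeta)=\sum_\lambda\int_{\Gamma_1\times\cdots\times\Gamma_n}F_k^\lambda(z)\prod_{i=1}^n\kappa_k(z_i)\,dz .$$
The integrand is $O(e^{-k|v|})$ on the tube, so the integrals converge and do not depend on the choice of contours.

\begin{lemma}\label{mero}
$Z_k$ extends to a meromorphic function on a neighbourhood of $(0,\infty)\times\{0\}$ in $\C\times\C^{n+2}$. Its poles lie on the hyperplanes where a left and a right pole coincide. Its Taylor coefficients $Z_{k,\beta}(\tau)$ in $\zeta$ at $\zeta=0$ are meromorphic near $(0,\infty)$.
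\end{lemma}

\begin{proof}
For complex $\tau$ near a given positive value, we tilt the ends of the contours so that they are vertical in the variable $z/\sqrt\tau$. By \eqref{asy} the integrand still decays exponentially, locally uniformly in the parameters.

Locally in the parameters we can write $\kappa_k=g/P_-P_+$. Here $g$ is holomorphic on a slightly larger strip, and $P_-$ and $P_+$ are the monic polynomials whose zeros are the left, respectively right, poles in that strip. Their resultant is $R=U_-P_-+U_+P_+$, for polynomials $U_\pm$ which depend holomorphically on the parameters. Thus
$$R\kappa_k=gU_-/P_++gU_+/P_- .$$
The first term can be integrated along $\re z=c_i$ and the second along $\re z=c_i+(k+1)\tau$. Doing this in each variable, we see that $Z_k$ becomes holomorphic when multiplied by a product of such resultants. The polar hyperplanes are $\sigma+1+a+(a'-k)\tau=0$ with $a,a'\geq0$. None of them contains the line $\zeta=0$, which gives the last statement.
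\end{proof}

\begin{lemma}\label{small}
For each $k$ and $\beta$ there is a $C$ such that $|Z_{k,\beta}(\tau)|\leq\tau^{-C}e^{-h/\tau}$ for small $\tau>0$.
\end{lemma}

\begin{proof}
Since $c_i<0$, we can for small $\tau$ take $\Gamma_i$ to be the line $\re z=c_i+(k+1)\tau$. On this line Lemma \ref{est} applies to both double sines in $\kappa_k$, with $\theta=-c_i$ and $\theta=1+c_i$. The main terms cancel, because $\Psi(1-z)=-\Psi(z)$. We are left with
$$\log|\kappa_k(z_i)|\leq-\pi Ak|v_i|+O(\log\tfrac1\tau).$$
Together with \eqref{Fbound} this gives $|Z_k(\tau,\zeta)|\leq\tau^{-C}e^{-h/\tau}$ on the polydisc of radius $\tau/10$. The Lemma follows from Cauchy's estimates.
\end{proof}

\begin{lemma}\label{rec}
There are integers $I$ and $K$ with the following property. Let $c_1,\ldots,c_d$ be meromorphic near $(0,\infty)$, let $p\geq1$ and put
$$Y_{k,\beta}(\tau)=Z_{k,\beta}(\tau)-\sum_{j=1}^dc_j(\tau)Z_{k,\beta}(\tau+2j).$$
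If $Y_{k,\beta}=0$ for $|\beta|<p$ and $K\leq k<K+I$, then $Y_{k,\beta}=0$ for $|\beta|<p$ and all $k\geq K$.
\end{lemma}

\begin{proof}
Let $f_k(z)=F_k^\lambda(z)\prod\kappa_k(z_i)$, taken at $u=0$. For $0\leq g\leq I$ and $w\in\{0,\ldots,I\}^n$ consider the ratios $f_{k+g}(z+w\tau)/f_k(z)$. They do not depend on $\lambda$. By the first equation in \eqref{FE}, each double sine contributes $O(I)$ sines or inverse sines, taken from a list of length $O(I)$ which is independent of $g$ and $w$.

After multiplication by a common denominator, the ratios are therefore Laurent polynomials in the $n$ variables $e^{i\pi z_i}$, of degree $O(I)$. Their coefficients are Laurent polynomials in
$$x=e^{i\pi\tau},\qquad y=e^{i\pi k\tau},\qquad e^{i\pi\sigma},\qquad e^{i\pi\eta},$$
which we regard as independent variables. There are $(I+1)^{n+1}$ ratios, and they lie in a space of dimension $O(I^n)$. So for a suitable $I$ there is a relation
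$$\sum_{g,w}p_{g,w}\,f_{k+g}(z+w\tau)=0,$$
where the $p_{g,w}$ are Laurent polynomials in these four variables, not all zero.

Let $k>2I+1$ and let $\tau$ be small. The lines $\re z_i=c_i+(k+I+1+w_i)\tau$ are then admissible contours for $Z_{k+g}$, for all $g$ and $w$. We multiply the relation by $e^{2\pi iu\cdot z/\tau}$, integrate over $\re z_i=c_i+(k+I+1)\tau$ and sum over $\lambda$. The result is
\begin{equation}\label{recur}
\sum_{g=0}^IP_g\,Z_{k+g}=0,\qquad P_g=\sum_wp_{g,w}e^{-2\pi iu\cdot w}.
\end{equation}
By Lemma \ref{mero} this holds for all $\tau>0$. The $P_g$ are not all zero, and they are unchanged by $\tau\mapsto\tau+2$. Hence the power series $\sum_\beta Y_{k,\beta}\zeta^\beta$ also satisfy \eqref{recur}.

Expand $P_g=\sum_\beta P_{g,\beta}(x,y)\zeta^\beta$, and order the multi-indices first by degree and then lexicographically. Let $\beta_0$ be the least one for which some $P_{g,\beta_0}\neq0$, and let $g_0$ be the largest such $g$. Choose $K>2I+1$ so that the Laurent polynomial $P_{g_0,\beta_0}(x,x^k)$ is non-zero for all $k\geq K$.

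Let $|\beta|<p$, and suppose that $Y_{k,\beta'}=0$ for all $\beta'<\beta$ and all $k\geq K$. The coefficient of $\zeta^{\beta_0+\beta}$ in \eqref{recur} then reads
$$\sum_{g\leq g_0}P_{g,\beta_0}(x,x^k)\,Y_{k+g,\beta}=0,\qquad k\geq K .$$
Induction on $k$ gives $Y_{k,\beta}=0$ for all $k\geq K$, and induction on $\beta$ completes the proof.
\end{proof}

We now explain how $J$ is recovered from the integrals. Let $p_0=B(|\cN|+|\cD|)$.

\begin{lemma}\label{far}
Let $\tau_0=r/N$ in lowest terms, with $N\geq2$. Then
$$G_{\tau_0}(t,\zeta)=(\sigma-Nt)^{(2A-1)n}Z_N(\tau_0+t,\zeta)$$
is holomorphic near $t=0$, $\zeta=0$. Along the curve $\zeta(t)=(0,Nt,t)$ we have
$$G_{\tau_0}(t,\zeta(t))=E(t)\big(J(\tau_0)+O(t)\big),$$
where $E$ depends on $\tau_0$ only modulo $2$, and vanishes to order exactly $p_0$ at $t=0$.
\end{lemma}

\begin{proof}
Put $\tau=\tau_0+t$ and $\epsilon=\sigma-Nt$. Then
$$\kappa_N(z)=\big(s(-z)s(z+1-r+\epsilon)\big)^A .$$
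At $t=\epsilon=0$ a left pole meets a right pole only if $a+a'r/N=r-1$ for some $a,a'\geq0$, which forces $a'=0$. So the only collisions are at $z=m$, $0\leq m\leq r-1$. They occur between the simple pole of $s(-z)$ at $m$ and the simple pole of the other factor at $m-\epsilon$.

Replace $\Gamma_i$ by a vertical line near $\re z=c_i$, together with small circles around the left poles to the right of it. All the pieces depend holomorphically on $(t,\epsilon)$, except for the residues at the points $m-\epsilon$. For a holomorphic function $\phi$, such a residue of $\phi\kappa_N$ is $\epsilon^{1-2A}$ times a holomorphic function of $(t,\epsilon)$. The value of that function at $\epsilon=0$ is
$$\binom{2A-2}{A-1}(\rho_m\rho_{r-1-m})^A\,\phi(m).$$
Applying this in each variable, we see that $G_{\tau_0}$ is holomorphic. At $t=0$ we have $|(m)!\,(r-1-m)!|=|(r-1)!|=r$. Since $A$ is even, \eqref{val} gives $(\rho_m\rho_{r-1-m})^A=(4\pi^2N)^{-A}$ at $t=0$. Along the curve $\epsilon$ vanishes, so
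\begin{equation}\label{Gsum}
G_{\tau_0}(t,\zeta(t))=\gamma_N\sum_{m\in\{0,\ldots,r-1\}^n}(1+O(t))\sum_\lambda F_N^\lambda(m),
\end{equation}
where $\gamma_N\neq0$ depends only on $N$, $A$ and $n$, and where $u=0$ and $\eta=t$.

If $m\notin\Omega_r$, then $L(m)\leq0$ for some $L\in\cD$. In that case $L(m)-BN\tau$ is a pole of $s$, and $F_N^\lambda(m)=0$ identically in $t$. If $m\in\Omega_r$, we remove the shifts by $BN\tau$ using \eqref{FE}. The signs $(-1)^{L(m)}$ cancel, since $B$ is even. As $F$ has natural boundaries, we get
$$\sum_\lambda F_N^\lambda(m)=E_0(t)\big(F_{\tau_0}(m)+O(t)\big),$$
where
$$E_0(t)=\Big(\prod_{a=0}^{BN-1}2\sin\pi(t+a\tau)\Big)^{|\cN|}\Big(\prod_{a=1}^{BN}2\sin\pi a\tau\Big)^{|\cD|}.$$
In each of these two products, the factors which vanish at $t=0$ are the $B$ factors with $N\mid a$, and they vanish simply. The Lemma follows from \eqref{Gsum} with $E=\gamma_NE_0$.
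\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Let $p=p_0+1$. Let $W(\tau)$ be the vector whose entries are the $Z_{k,\beta}(\tau)$ with $|\beta|<p$ and $K\leq k<K+I$. Let $d$ be the least integer for which
$$W(\tau),\ W(\tau+2),\ \ldots,\ W(\tau+2d)$$
are linearly dependent over the field of meromorphic functions near $(0,\infty)$. The first $d$ of these vectors have a non-zero $d\times d$ minor. Translating by $2$, we see that so have the last $d$. Hence
$$W(\tau)=\sum_{j=1}^dc_j(\tau)W(\tau+2j)$$
with meromorphic coefficients $c_j$.

The vectors $W(\tau+2j)$, $j\geq1$, are meromorphic at $\tau=0$. So their entries, and the inverse of the non-zero minor, are bounded by a power of $1/\tau$ for small $\tau>0$. By Cramer's rule and Lemma \ref{small}, the $c_j$ have no poles on some interval $(0,\tau_*)$, and they satisfy $|c_j(\tau)|\leq\tau^{-C}e^{-h/\tau}$ there. We may assume that $\tau_*<1/K$.

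Let $\tau_0=r/N<\tau_*$, so that $N>K$. By Lemma \ref{rec}, $Y_{N,\beta}=0$ for $|\beta|<p$. All the numbers $\tau_0+2j$ have denominator $N$. Therefore, by Lemma \ref{far}, the function
$$G_{\tau_0}(t,\zeta)-\sum_{j=1}^dc_j(\tau_0+t)\,G_{\tau_0+2j}(t,\zeta)$$
is holomorphic near the origin. Its Taylor coefficients in $\zeta$ of order less than $p$ vanish for small $t\neq0$, hence for all small $t$. Along the curve $\zeta(t)$ it is thus $O(t^{p_0+1})$. The factor $E(t)$ is the same for all the terms. Dividing by it and letting $t\to0$, we obtain $J(\tau_0)=\sum_jc_j(\tau_0)J(\tau_0+2j)$.
\end{proof}

\section{The height of the Turaev-Viro summand.}\label{HT}

We shall now apply Theorem \ref{gen} to \eqref{TVsum}. Suppose that the triangulation has $t$ tetrahedra and a semi-angle structure of volume $V$. It then has $t$ edges and $2t$ faces. We take a variable $z_e$ for each edge and a variable $z_\Delta$ for each tetrahedron. We regard $T_f$, $T_i$ and $Q_m$ as linear functions of the $z_e$, and put
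\begin{multline}\label{TVterm}
F_\tau(z)=\prod_e2\sin\frac{\pi(2z_e+1)}\tau\ \prod_fe^{i\pi T_f}\frac{\prod_{e\subset f}s(T_f-2z_e+1)}{s(T_f+2)}\\
\times\prod_\Delta\frac{e^{i\pi z_\Delta}\,s(z_\Delta+1)}{\prod_is(z_\Delta-T_i)\prod_ms(Q_m+2-z_\Delta)}.
\end{multline}
When we expand the sines, this takes the form \eqref{term}. The index $\lambda$ is a choice of signs $\varepsilon_e=\pm1$, one for each edge, and $\nu_\lambda\cdot z=\sum\varepsilon_ez_e$.

\begin{lemma}\label{ident}
$F$ has natural boundaries, and $J(\tau)=(-\tau)^t\,\TV(X;\tau)$ whenever the right hand side is defined.
\end{lemma}

\begin{proof}
Write $z_e=x_e$ and $z_\Delta=y+1$. A point of $\Omega_r$ satisfies $T_i\leq y\leq Q_m$ and $y\leq r-2$ in every tetrahedron. So the corner numbers $Q_m-T_i$ are non-negative and all $T_f\leq r-2$. Hence $\Omega_r$ is exactly the range of summation in \eqref{TVsum}, and on it all the arguments of $s$ lie in $[1,r]$.

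By \eqref{val}, $s(m+1)=\tau^{-1/2}\delta^m[m]!$ with $\delta=2\sin(\pi/\tau)$. Each edge and each tetrahedron contributes a factor $\delta$, and each face a factor $\delta^{-1}$, so these cancel. There are $7t$ double sines in the numerator and $9t$ in the denominator, which gives $\tau^t$. Finally each tetrahedron contributes a sign $-1$.
\end{proof}

For the point $c$ we take
$$c_e=-\frac12,\qquad c_\Delta=\frac{\omega}{2\pi}-1,$$
where $\omega\in[0,\pi]$ will depend on $\Delta$ and on the signs. At $c$, the arguments in the face factors all equal $\frac12$, so the faces contribute nothing to \eqref{height}. The arguments $z_\Delta+1$, $z_\Delta-T_i$ and $Q_m+2-z_\Delta$ equal $\frac\omega{2\pi}$, $\frac12+\frac\omega{2\pi}$ and $1-\frac\omega{2\pi}$, which lie in $[0,1]$. Put $Q_4=0$ and $w=v_\Delta$. By the symmetries of $\Psi$, the contribution of $\Delta$ to \eqref{height} is
$$H_\omega=\sum_{i=1}^4\Psi\Big(\frac{\pi-\omega}{2\pi}+i\big(w-T_i(v)\big)\Big)+\sum_{m=1}^4\Psi\Big(\frac\omega{2\pi}+i\big(w-Q_m(v)\big)\Big),$$
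where the factor $i$ in front of the brackets is $\sqrt{-1}$.

\begin{prop}\label{tet}
Let $\alpha_1,\alpha_2,\alpha_3\geq0$ have sum $\pi$, and let $\alpha_e$ denote the angle at the edge $e$ of $\Delta$. For any signs $\varepsilon_e$ on the six edges there is an $\omega\in[0,\pi]$ such that, for all $w$ and $v$,
$$H_\omega\leq\sum_e\varepsilon_e\alpha_ev_e-\frac1\pi\vol(\alpha_1,\alpha_2,\alpha_3).$$
\end{prop}

\begin{proof}
Suppose that $|f_i|\leq\omega/2$ and $|g_m|\leq(\pi-\omega)/2$, for $i,m=1,\ldots,4$. By Lemma \ref{tangent},
$$H_\omega\leq\sum_if_i(T_i-w)+\sum_mg_m(Q_m-w)-\frac S{2\pi},$$
where
$$S=\sum_iD(\pi-\omega,f_i)+\sum_mD(\omega,g_m).$$
We must choose $\omega$, $f$ and $g$ so that the linear part is $\sum\varepsilon_e\alpha_ev_e$ and $S=2\vol(\alpha_1,\alpha_2,\alpha_3)$.

Number the vertices so that $T_i$ belongs to the face opposite vertex $i$. For $\{m,m',m''\}=\{1,2,3\}$, let the edges $m4$ and $m'm''$ be those which have angle $\alpha_m$ and are omitted from $Q_m$. Put
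$$\hat f_0=\tfrac12(f_1+f_2+f_3+f_4),\qquad \hat f_m=\tfrac12(f_m+f_4-f_{m'}-f_{m''}).$$
The $f_i$ are then the four numbers $\frac12(\hat f_0\pm\hat f_1\pm\hat f_2\pm\hat f_3)$ with an even number of minus signs. We do the same for $g$.

The coefficient of $w$ vanishes if $\hat f_0+\hat g_0=0$. In that case the coefficients of $v_{m4}$ and $v_{m'm''}$ are $-\hat f_m-\hat g_m$ and $\hat f_m-\hat g_m$. So for each $m$ the signs require one of $\hat f_m,\hat g_m$ to be $0$, and the other to be $\alpha_m$ with a prescribed sign. This problem is symmetric under interchanging $f$ with $g$ and $\omega$ with $\pi-\omega$. We may therefore assume that at least two of the three angles go to $\hat g$.

Suppose first that exactly two do, say $\hat f_1=\pm\alpha_1$, $\hat g_2=\pm\alpha_2$ and $\hat g_3=\pm\alpha_3$. We take $\omega=\alpha_1$ and $\hat f_0=\hat g_0=0$. Then $|f_i|=\omega/2$, and the $g_m$ are the four numbers $\frac12(\pm\alpha_2\pm\alpha_3)$. Six of the terms in $S$ vanish, and each of the other two is $\vol(\alpha_1,\alpha_2,\alpha_3)$.

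Suppose next that $\hat g_m=\pm\alpha_m$ for $m=1,2,3$, and let $\delta$ be the product of the three signs. For $0\leq\omega\leq\min\alpha_m$ we take $\hat f_0=-\hat g_0=\delta\omega$. Then $|f_i|=\omega/2$, and the four numbers $\delta g_m$ are $(\pi-\omega)/2$ and the three numbers $\alpha_m-(\pi+\omega)/2$. They lie in the allowed range, and
$$S=\sum_{m=1}^3\vol(\omega,\alpha_m-\omega,\pi-\alpha_m).$$
If some $\alpha_m$ is zero we take $\omega=0$, and both $S$ and $\vol(\alpha_1,\alpha_2,\alpha_3)$ vanish.

Otherwise let $a_1a_2a_3$ be a triangle in $\C$ with angles $\alpha_m$, and let $\omega$ be its Brocard angle. The Brocard point $o$ divides the triangle into three triangles with angles $(\omega,\alpha_m-\omega,\pi-\alpha_m)$. By the five term relation for the points $\infty,o,a_1,a_2,a_3$, the sum $S$ equals the volume of the ideal tetrahedron $\infty a_1a_2a_3$ plus that of $oa_1a_2a_3$. Inversion at $o$ takes $a_1a_2a_3$ to a triangle with angles
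$$\angle a_{m'}oa_{m''}-\angle a_{m'}a_ma_{m''}.$$
Each of these is $\pi$ minus two different angles of the triangle, and they are again $\alpha_1,\alpha_2,\alpha_3$ in some order. Thus $S=2\vol(\alpha_1,\alpha_2,\alpha_3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix the signs and add the inequalities of Proposition \ref{tet} over all tetrahedra. The angles around each edge add up to $2\pi$, so
$$\sum_\Delta H_\omega-2\pi\sum_e\varepsilon_ev_e\leq-\frac V\pi .$$
Hence \eqref{TVterm} has height at least $V/\pi$. Theorem \ref{gen} and Lemma \ref{ident} now give \eqref{rel}, once we absorb the factors $((\tau+2j)/\tau)^t$ in the $c_j$. For $\tau=3/N$ the left hand side of \eqref{rel} is $1$, by \eqref{TV3}. This gives \eqref{growth} after enlarging $C$. The last statement follows from the end of Section \ref{SS}.
\end{proof}

\section{Gluing along straight curves.}\label{SC}

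To treat arbitrary knots we need semi-angle structures on certain manifolds which are not hyperbolic. Recall that ideal triangulations are dual to special spines \cite{Ma}. Tetrahedra correspond to vertices of the spine, faces to triple lines and edges to regions, which are discs. A semi-angle structure assigns angles to the six corners at each vertex, equal on opposite corners, such that each region has total angle $2\pi$. The boundary of the manifold is tiled by two copies of each region, one for each of its sides.

\begin{definition}
A simple closed curve in $\partial X$, transverse to the tiling and not contained in a tile, is straight if each arc in which it crosses a tile has total angle $\pi$ on either side.
\end{definition}

\begin{prop}\label{glue}
Let $X_1$ and $X_2$ have ideal triangulations with semi-angle structures of volumes $V_1$ and $V_2$, and let $\gamma_i\subset\partial X_i$ be straight. Let $X$ be obtained by identifying annular neighbourhoods of $\gamma_1$ and $\gamma_2$. Then $X$ has an ideal triangulation with a semi-angle structure of volume $V_1+V_2$.
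\end{prop}

\begin{proof}
Let $P_i$ be the spine of $X_i$, and project $\gamma_i$ to $P_i$. We think of each region as a round disc, and arrange that the arcs of the projection are straight chords in general position. Two chords can cross only if they come from opposite sides of the region. The mapping cylinders of the two projections together form an annulus $\mathcal A$, and $P=P_1\cup\mathcal A\cup P_2$ is a simple spine of $X$. Its regions are $\mathcal A$ and the pieces into which the chords cut the old regions.

We keep the angles at the old vertices. There are two kinds of new vertices, and at both we assign angles as follows.
\begin{itemize}
\item Where $\gamma_i$ crosses a triple line, the corner in $\mathcal A$ and the opposite corner get the angle $0$. The four corners at the ends of the two chords get $\pi/2$.
\item Where two chords cross, the two corners in $\mathcal A$ get the angle $0$. Each of the four quadrants faces an arc of the boundary of the old region, and it gets $\pi$ minus the total angle on that arc.
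\end{itemize}
Since the curves are straight, these angles lie in $[0,\pi]$, opposite corners agree, and the three values at a vertex have sum $\pi$.

We claim that each piece of an old region $R$ has total angle $2\pi$. Define a direction $\varphi\in\R/2\pi\Z$ along $\partial R$, which is constant on the sides and increases at each corner by its angle. Give a chord, oriented away from its endpoint $a$, the direction $\varphi(a)+\pi/2$. Along the boundary of a piece, the direction then increases at each corner by the angle we have assigned. So the total angle of a piece is a non-negative multiple of $2\pi$.

This total is not zero. For otherwise the piece would be bounded by chords only, all with the same direction. These chords would all start in one interval of $\partial R$ on which $\varphi$ is constant, and all end in another, disjoint from the first. Some linear function would then increase along each of them, which is impossible around a closed polygon.

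If $R$ has $l$ chords with $l'$ crossings, then it has $1+l+l'$ pieces, and the sum of all their angles is $2\pi+2\pi l+2\pi l'$. The claim follows.

The annulus $\mathcal A$ has total angle $0$. We cut it into a disc by a lune move \cite{Ma} along an arc joining its two boundary circles. This creates two vertices and a new bigon. At each of the two vertices the corner in the bigon is opposite to the corner in the cut annulus. We give these corners the angle $\pi$ and all the others the angle $0$.

The spine is now special, and each of its regions has total angle $2\pi$. Every new vertex has a zero angle, so the volume is $V_1+V_2$.
\end{proof}

We shall use two examples. The exterior $E$ of the figure eight knot consists of two regular ideal tetrahedra. Its cusp torus is triangulated by equilateral triangles, and a meridian is one of their edges. It has three angles $\pi/3$ on each side, so the meridian is straight.

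The second example comes from Lackenby's taut ideal triangulations \cite{La}. These carry a semi-angle structure with all angles $0$ or $\pi$, and their faces form a branched surface which is smooth across the angles $\pi$.

\begin{theorem}[Lackenby]\label{Lack}
If the exterior of a non-trivial knot contains no essential annulus, then it has a taut ideal triangulation whose branched surface carries a Seifert surface.
\end{theorem}

This is Theorem 1 of \cite{La} together with its proof. The triangulation is built there from a sutured manifold hierarchy, whose first surface can be any minimal genus Seifert surface. That surface is carried by the result, and it is in this form that the Theorem is applied in \cite{La} to the singular genus.

The boundary of a carried surface passes each vertex of the cusp triangulation with exactly one angle $\pi$ on either side. So in the situation of Theorem \ref{Lack} the longitude is straight.

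\section{Detection of the unknot and pseudo-Anosov mapping classes.}\label{AP}

\begin{proof}[Proof of Theorem \ref{unknot}]
Suppose that $K$ is a non-trivial knot with the same coloured Jones polynomials as the unknot. Let $K'$ be its untwisted Whitehead double. The coloured Jones polynomials of a satellite are linear combinations of those of its companion, with coefficients depending only on the pattern. The double of the unknot is the unknot. Hence $K'$ also has the coloured Jones polynomials of the unknot.

The knot $K'$ is non-trivial. Its exterior $W$ contains no essential annulus, since the piece of its torus decomposition which meets $\partial W$ is the hyperbolic Whitehead link complement.

Let $X$ be obtained from $W$ and the figure eight knot exterior $E$, by identifying an annular neighbourhood of the longitude of $K'$ with one of the meridian of the figure eight knot. By Theorem \ref{Lack} and Proposition \ref{glue}, $X$ has an ideal triangulation with a semi-angle structure of volume $\Vol(E)>0$. By \eqref{growth}, the numbers $\TV_r(X,q)$ are unbounded.

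On the other hand, we can write $X=W\cup Y$, where $Y$ is the union of $E$ and a collar on $\partial W$. Let $X_0=W_0\cup Y$, where $W_0$ is the exterior of the unknot, with the meridians and longitudes matched. Up to a common normalization, the coordinates of $Z_r(W)$ in the basis of coloured solid tori are the values of the coloured Jones polynomials of $K'$. Hence $Z_r(W)=Z_r(W_0)$ up to a root of unity. By the gluing axiom and Theorem \ref{TQFT},
$$\TV_r(X,q)=\TV_r(X_0,q)$$
for all $r$ and $q$.

Now $W_0$ is a solid torus, in which the longitude bounds a disc. So $X_0$ is obtained from $E$ by attaching a $2$-handle along the meridian, which gives a ball, and then a $1$-handle. Thus $X_0$ is a solid torus and $\TV_r(X_0,q)=1$. This is a contradiction.

The second statement follows, since the Taylor coefficients at $1$ of the coloured Jones polynomials are rational valued finite type invariants \cite{BL}.
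\end{proof}

\begin{proof}[Proof of Theorem \ref{AMUT}]
Let $\Sigma$ be the surface and $\Sigma_f$ the mapping torus. By Thurston's Theorem \cite{O}, its interior is a cusped hyperbolic three manifold. Let $\rho_{r,c}$ be the quantum representation at $q$ with boundary colours $c$. By Theorem \ref{TQFT} and the axioms of a TQFT (see \cite{DK}),
$$\TV_r(\Sigma_f,q)=\sum_c|{\rm Tr}\,\rho_{r,c}(f)|^2 .$$
Suppose that $\rho_{r,c}(f)$ has finite projective order for all $c$. By Galois conjugation, this does not depend on the choice of the primitive root $q$. Since $\rho_{r,c}(f)$ preserves a non-degenerate Hermitian form, all its eigenvalues then have modulus one. So $\TV_r(\Sigma_f,q)\leq r^{C'}$ for all primitive $q$, where $C'$ depends only on $\Sigma$.

By \eqref{growth}, for every large even $N$ prime to $3$ this bound fails at one of the levels $r=2jN+3$, $1\leq j\leq d$. These levels are at most $2dN+3$, and each level arises from at most $d$ values of $N$. Hence the levels at which $f$ has infinite order have positive lower density.
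\end{proof}

\end{document}
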